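\documentclass[11pt,a4paper]{article}
\usepackage[english]{babel}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hmargin=2.2cm,vmargin=2.5cm]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\dd}{\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\Ext}{{\textstyle\bigwedge}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

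\title{The rigid characteristic classes of a foliation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
The secondary characteristic classes of a foliation of codimension $q$ come from the cohomology of a finite-dimensional algebra $WO_q$. Some of them, called rigid, stay constant along every deformation of the foliation. The question whether a rigid secondary class of $WO_q$ can be non-zero goes back to the 1970s. We show that it can, for $q=5$ and for every $q\geq 7$. The number of independent rigid classes grows exponentially with $q$, already for real analytic foliations.

\smallskip\noindent
The construction uses the same transverse directions twice, once for a flat bundle of arithmetic origin and once for the curvature of a Poincar\'e line bundle. It also gives explicit real analytic foliations on closed manifolds which are homotopic as plane fields but not as foliations.

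\smallskip\noindent
For holomorphic foliations with trivialized normal bundle we prove that there is no relation at all: in every codimension, the whole Gelfand--Fuks cohomology injects into the cohomology of one algebraic example.

\medskip\noindent
\textbf{Keywords}: Foliations, secondary characteristic classes, deformations, Gelfand--Fuks cohomology.
\end{abstract}

\tableofcontents

\section{Introduction}

Regular foliations of the same dimension and codimension all look alike locally, so that their invariants are global. Singular foliations have local invariants as well. Laurent-Gengoux, Lavau, and Strobl \cite{LLS} treat both at once. To a foliation admitting a geometric resolution they attach a $Q$-manifold, unique up to homotopy, and they ask which invariants can be read off from it. One of these is its cohomology, the universal foliated cohomology, which contains a distinguished element, the modular class \cite{Lavau}. For a regular foliation this is the cohomology of the forms along the leaves, and the modular class is the first of a series of classes $h_1,h_3,h_5,\dots$ of degrees $1,5,9,\dots$

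These classes lie in a space which changes with the foliation. To compare two foliations on the same manifold $M$, one wants classes in $H^\bullet(M;\R)$. They are obtained by multiplying the $h_i$ by Chern forms $c_j$ of the normal bundle. If the codimension is $q$ and $c_J=c_{j_1}\cdots c_{j_k}$ has weight $|J|=j_1+\dots+j_k$, the form $h_ic_J$ is closed as soon as $i+|J|>q$. This gives the \emph{secondary characteristic classes} \cite{BR,BH}, of which the Godbillon--Vey class $h_1c_1^q$ is the best known.

The Godbillon--Vey class can vary continuously with the foliation \cite{Th72}. In contrast, Heitsch \cite{He73} showed that $h_ic_J$ is constant along every deformation if $i+|J|>q+1$. These \emph{rigid} classes are therefore the ones which could prove that a foliation cannot be deformed into another one. Two questions have accompanied the theory since its beginning, see \cite{Lawson,Hu09}. Are the secondary classes linearly independent, that is, is every non-trivial combination of them non-zero on some foliation? And, to begin with, is any of the rigid ones ever non-zero? These questions arise for regular foliations already, and they have to be answered there before one can hope to use such invariants for singular ones.

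We answer the second question in the positive. The first example is the class
$$ h_3\,c_2^2\in H^{13}(M;\R) $$
of a real analytic foliation of codimension five. We also answer the first question, completely and in the positive, for holomorphic foliations with trivialized normal bundle.

Let us explain where the difficulty lies. The standard way to make $h_i$ non-zero is to take a flat bundle of rank $i$ and to projectivize it, which takes $i-1$ transverse directions. By Bott's vanishing theorem, a non-zero $c_J$ takes at least $|J|$ transverse directions. The product of two such examples thus has codimension at least $i+|J|-1$, one more than rigidity allows. Hence some directions have to serve both purposes. We let $\SL_n(\Z)$, or $\SL_n(\Q)$, act on $\R^n$ together with the translations. The linear part of this action produces the classes $h_i$, and it uses no curvature. The same $n$ directions are then still free to carry the curvature of the Poincar\'e line bundle on the product of a torus with its dual. This bundle is invariant under the linear group, it is flat along the dual torus, and the $n$-th power of its Chern class is non-zero. Making it part of the normal bundle takes two more directions, however large $n$ is.

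The paper is organized as follows. Section \ref{sec:main} contains the definitions and the statements. Section \ref{sec:real} deals with real foliations. In Section \ref{sec:formula} we compute the secondary classes when the normal bundle has a flat quotient, and in Section \ref{sec:arith} we construct the foliations to which this computation is applied. The theorems on independence and on non-vanishing are proven in Sections \ref{sec:proofA} and \ref{sec:proofB}. Section \ref{sec:closed} gives the examples on closed manifolds and can be read directly after Section \ref{sec:formula}. Section \ref{sec:hol} treats holomorphic foliations.

\subsection*{Relation to other work}

Many secondary classes which are not rigid are known to be independent, by the work of Kamber and Tondeur \cite{KT}, Baker \cite{Baker}, and Heitsch \cite{He78}, among others. General independence results were announced by Fuks \cite{Fuks}. We know of no complete proof of them, and the survey \cite{Hu09} treats the problem as open.

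The closest results are due to Hurder. For real foliations with a \emph{chosen trivialization} of the normal bundle there are additional classes $h_2,h_4,\dots$, and he showed by homotopy theory that certain rigid classes built from these are non-zero \cite{Hu81,Hu24}. In \cite{Hu24} this yields abstractly constructed foliations which are homotopic as plane fields only. The classes studied here involve no such choice. As far as we know, none of the rigid ones was known to be non-zero. In the holomorphic case Hurder proved the independence of a family of rigid classes \cite{Hu82}. Theorem \ref{thm:hol} extends this to all classes.

Several ingredients are borrowed. Products of the $h_i$ with an invariant transverse volume were studied by Hurder \cite{Hu83}. The new step is to turn this volume into a Pontryagin form of the foliation itself. The classes of flat arithmetic bundles are those of Borel \cite{Borel} and of Borel and Yang \cite{BY}. The use of a linear vector field on spheres around the singular set of a singular foliation comes from Baum and Bott \cite{BB} and Heitsch \cite{He78}; see \cite{CS} for a recent account of the corresponding residues. The space used in Section \ref{sec:hol} is familiar from toric topology \cite{DJ}.

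\section{Main results}\label{sec:main}

Give the variable $c_i$ the weight $i$ and the degree $2i$. For $\mathbb K=\R$ or $\C$, let $\mathbb K[c_1,\dots,c_q]_q$ be the quotient of the polynomial algebra by the monomials of weight greater than $q$. Consider the differential graded algebras
$$ WO_q=\Ext(h_i : i \text{ odd},\ i\le q)\otimes\R[c_1,\dots,c_q]_q,\qquad
W_q=\Ext(h_1,\dots,h_q)\otimes\C[c_1,\dots,c_q]_q, $$
where $h_i$ has degree $2i-1$, $\dd h_i=c_i$, and $\dd c_i=0$. A smooth foliation $\cF$ of codimension $q$ on $M$ defines an algebra morphism
$$ H^\bullet(WO_q)\to H^\bullet(M;\R),\qquad \xi\mapsto \xi(\cF), $$
which we recall in Section \ref{sec:formula}. Foliations are regular unless we say otherwise.

\begin{definition}
A class in $H^\bullet(WO_q)$ is \emph{secondary} if its degree is greater than $2q$. It is \emph{rigid} if it lies in the image of the natural map $H^\bullet(WO_{q+1})\to H^\bullet(WO_q)$.
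\end{definition}

A smooth family $(\cF_s)_{s\in[0,1]}$ of foliations of codimension $q$ is a foliation of codimension $q+1$ on $M\times[0,1]$. For this reason $\xi(\cF_s)$ does not depend on $s$ if $\xi$ is rigid \cite{He73}.

We write $p_j=c_{2j}$ for the Pontryagin classes. For a monomial $p_J=p_{j_1}\cdots p_{j_k}$, we denote by $|J|=2(j_1+\dots+j_k)$ its weight. For a non-empty set $I$ of odd integers between $1$ and $q$, we let $h_I$ be the product of the $h_i$ with $i\in I$, in increasing order. We call the monomial $h_Ip_J$ \emph{admissible} if
$$ |J|\le q<\min I+|J|. $$
It is then a cocycle of $WO_q$ and its class is secondary. This class is rigid if $q+1<\min I+|J|$, because the same monomial is then a cocycle of $WO_{q+1}$.

Our first main result is the following one.

\begin{theorem}\label{thm:A}
Let $m\ge1$ and $q\geq 2m+3$. Consider the admissible monomials $h_Ip_J$ of $WO_q$ for which $p_J$ involves only $p_1,\dots,p_m$ and
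$$ \max I\le q-2m,\qquad |J|\le q-m . $$
For every non-trivial linear combination $\xi$ of these monomials there is a real analytic foliation $\cF$ of codimension $q$ with $\xi(\cF)\neq0$.
\end{theorem}

The case $m=1$ answers the question about rigid classes.

\begin{corollary}\label{cor:rigid}
The following secondary classes are rigid, and they are linearly independent on real analytic foliations of codimension $q$:
\begin{enumerate}
\item for odd $q\ge5$, the $2^{(q-3)/2}-1$ classes $h_I\,p_1^{(q-1)/2}$ with $\emptyset\ne I\subset\{3,5,\dots,q-2\}$,
\item for even $q\ge8$, the $2^{(q-6)/2}-1$ classes $h_I\,p_1^{(q-2)/2}$ with $\emptyset\ne I\subset\{5,7,\dots,q-3\}$.
\end{enumerate}
\end{corollary}

Some of these classes are almost as rigid as a secondary class can be. For odd $q$, the class $h_{q-2}\,p_1^{(q-1)/2}$ comes from $H^\bullet(WO_{2q-4})$, whereas no admissible monomial of $WO_q$ remains a cocycle in $WO_{2q}$.

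If one asks only for the non-vanishing of each single class, and allows smooth foliations, the bound on the indices of the Pontryagin classes can be dropped.

\begin{theorem}\label{thm:B}
Let $h_Ip_J$ be an admissible monomial of $WO_q$ with $|J|<q$. If $p_J$ has at least $(\max I+1)/2$ factors, then $h_Ip_J$ is non-zero on some smooth foliation of codimension $q$.
\end{theorem}

The condition $|J|<q$ is automatic for odd $q$. For instance, all the rigid classes $h_3p_J$ in odd codimension are non-zero, with the possible exception of $h_3p_{(q-1)/2}$.

The foliations in the proofs of these two theorems live on open manifolds. By Remark \ref{rem:closed} below, the same classes are non-zero on smooth foliations of closed manifolds. In some codimensions there are closed examples which are real analytic and entirely explicit.

\begin{theorem}\label{thm:closed}
Let $r\geq5$ be odd. There is a closed manifold with real analytic foliations $\cF_0,\dots,\cF_r$ of codimension $r^2+2$ such that:
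\begin{enumerate}
\item their tangent bundles are homotopic as plane fields,
\item the rigid class $h_5\,p_1^{(r^2-1)/2}$ takes pairwise distinct non-zero values on them.
\end{enumerate}
In particular, no two of them are joined by a smooth family of foliations.
\end{theorem}

We now turn to the holomorphic setting. A holomorphic foliation of codimension $q$ on $M$, together with a trivialization of its normal bundle, defines a morphism $H^\bullet(W_q)\to H^\bullet(M;\C)$. By Gelfand and Fuks \cite{GF}, $H^\bullet(W_q)$ is the continuous cohomology of the Lie algebra of formal vector fields on $\C^q$.

\begin{theorem}\label{thm:hol}
For every $q\ge1$ there is a quasi-projective manifold $M$ with an algebraic foliation of codimension $q$ and an algebraic trivialization of its normal bundle such that
$$ H^\bullet(W_q)\longrightarrow H^\bullet(M;\C) $$
is injective.
\end{theorem}

\begin{remark}
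We do not prove the real analogue of Theorem \ref{thm:hol}. In particular, our method does not reach the rigid classes of $WO_q$ which contain an odd Chern class, such as $h_3c_3$. There are no rigid secondary classes for $q\le2$, so the codimensions in which the existence of a non-zero one remains undecided are $3$, $4$, and $6$.
\end{remark}

\section{Rigid classes of real foliations}\label{sec:real}

Cohomology has real coefficients throughout this section.

\subsection{Secondary classes: definitions and a formula}\label{sec:formula}

For a connection $\nabla$ with curvature $\Omega$ on a real vector bundle, the forms $c_i(\nabla)$ are defined by $\det(1+\Omega/2\pi)=\sum_i c_i(\nabla)$. The odd ones vanish if $\nabla$ preserves a metric. Given two connections $\nabla^0$ and $\nabla^1$, we integrate $c_i$ of the connection $(1-s)\nabla^0+s\nabla^1$ on $M\times[0,1]$ over the interval. This gives the transgression form $c_i(\nabla^0,\nabla^1)$. It satisfies
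$$ \dd c_i(\nabla^0,\nabla^1)=c_i(\nabla^1)-c_i(\nabla^0), $$
and $c_i(\nabla^0,\nabla^1)+c_i(\nabla^1,\nabla^2)-c_i(\nabla^0,\nabla^2)$ is exact. We refer to \cite{Bott} for these facts and for the rest of the classical material.

Let $\cF$ be a foliation of codimension $q$, and let $\cI$ be the ideal generated by the $1$-forms which vanish on the leaves. Then $\dd\cI\subset\cI$ and $\cI^{q+1}=0$. A \emph{foliated bundle} is a vector bundle with an atlas of local frames, the \emph{foliated frames}, whose transition matrices are locally constant along the leaves. The normal bundle $N$ is an example. A \emph{Bott connection} is a connection whose matrices in foliated frames have their entries in $\cI$. Bott connections exist by partitions of unity, and they satisfy $c_i(\nabla)\in\cI^i$. Hence every product of such forms of total weight greater than $q$ is zero. This is Bott's vanishing theorem. The characteristic morphism of $\cF$ is induced by
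$$ c_i\mapsto c_i(\nabla),\qquad h_i\mapsto c_i(\nabla^0,\nabla), $$
where $\nabla$ is a Bott connection and $\nabla^0$ a metric connection on $N$.

We call a foliated bundle \emph{flat} if it is given with foliated frames whose transition matrices are constant, and \emph{metric} if it is given with foliated frames whose transition matrices are orthogonal. In the first case it has a flat Bott connection, in the second case a metric one.

For a bundle $V$ with a flat connection $\nabla^V$ and a metric connection $\nabla^{V,0}$, and for odd $i$, the form
$$ b_i(V)=c_i(\nabla^{V,0},\nabla^V) $$
is closed. We use the same symbol for its class, and we put $b_i=0$ for $i<0$. These classes are additive in $V$, they change sign when $V$ is replaced by its dual, and $b_1(V)=0$ if the holonomy lies in $\SL_n(\R)$. In that case they are induced by invariant forms on $\SL_n(\R)/\SO_n$. The forms $b_3,b_5,\dots$ with index at most $n$ generate an exterior algebra, and for odd $n$ their product is an invariant volume form \cite{Borel,KT}.

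\begin{lemma}\label{lem:formula}
Let $0\to K\to N\to V\to0$ be an exact sequence of foliated bundles, where $N$ is the normal bundle of $\cF$ and $V$ is flat. Let $\nabla^K$ be a Bott connection and $\nabla^{K,0}$ a metric connection on $K$. For every admissible monomial, the class $(h_Ip_J)(\cF)$ is represented by
\begin{equation}\label{eq:general}
\prod_{i\in I}\Big(c_i(\nabla^{K,0},\nabla^K)+\sum_{j\ge0}b_{i-2j}(V)\,p_j(\nabla^{K,0})\Big)\ p_J(\nabla^K).
\end{equation}
In particular, if $K$ is metric, then
\begin{equation}\label{eq:formula}
(h_Ip_J)(\cF)=\prod_{i\in I}\Big(\sum_{j\ge0}b_{i-2j}(V)\,p_j(K)\Big)\ p_J(K).
\end{equation}
\end{lemma}

\begin{proof}
Locally the sequence splits as a sequence of foliated bundles. Gluing the local connections $\nabla^K\oplus\nabla^V$ by a partition of unity, we get a Bott connection $\nabla$ on $N$ which preserves $K$ and induces $\nabla^K$ and $\nabla^V$. Choose a smooth splitting $N=K\oplus V$ and consider the four connections
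$$ \nabla^{K,0}\oplus\nabla^{V,0},\qquad \nabla^{K,0}\oplus\nabla^V,\qquad \nabla^K\oplus\nabla^V,\qquad \nabla . $$
Let $i$ be odd. The transgression of $c_i$ from the first one to the second one is $\sum_j b_{i-2j}(V)p_j(\nabla^{K,0})$, because the odd forms of $\nabla^{K,0}$ vanish. From the second one to the third one it is $c_i(\nabla^{K,0},\nabla^K)$, because $\nabla^V$ is flat. The path from the third one to the fourth one is block triangular with constant diagonal blocks. Its transgression therefore vanishes, and $c_j(\nabla)=c_j(\nabla^K)$ for all $j$.

Thus the $i$-th factor in \eqref{eq:general} differs from the form representing $h_i$ by an exact form. We replace the factors one at a time. Since $c_i(\nabla)p_J(\nabla)=0$ for all $i\in I$, the product of $p_J(\nabla)$ with the remaining factors is closed at each step. So each replacement changes the total product by an exact form. If $K$ is metric, we take $\nabla^{K,0}=\nabla^K$ and obtain \eqref{eq:formula}.
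\end{proof}

We shall obtain foliations in the following way.

\begin{example}\label{ex:quotient}
Let a Lie group $G$, with countably many components and Lie algebra $\mathfrak g$, act locally freely on a manifold $Y$. For a principal $G$-bundle $P\to B$, the manifold $P\times_GY$ carries a foliation of codimension $\dim Y-\dim G$. Its leaves are the components of the images of the sets $P\times Gy$. Every $G$-equivariant vector bundle $E$ on $Y$ gives a foliated bundle $P\times_GE$, whose foliated frames come from the local $\mathfrak g$-invariant frames of $E$. The normal bundle corresponds to $E=TY/\mathfrak g$.
\end{example}

\subsection{Flat arithmetic bundles and Poincar\'e bundles}\label{sec:arith}

Fix $n\ge3$ and $m\geq1$.

\subsubsection{The group and its cohomology}

Let $\Pi$ be the discrete group of all transformations of $\R^n\times\C^{m+1}$ of the form
\begin{equation}\label{eq:action}
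(x,y_0,y_1,\dots,y_m)\longmapsto\big(gx+k,\ y_0,\ e^{2\pi\ii\,\ell_1(x)}y_1,\ \dots,\ e^{2\pi\ii\,\ell_m(x)}y_m\big),
\end{equation}
where $g\in\SL_n(\Q)$, $k\in\Q^n$, and the $\ell_j$ are affine functions with rational coefficients. The space $E\Pi\times_\Pi\R^n$ is a classifying space for $\Pi$. It carries the flat bundle $V$ defined by $g$, and the complex line bundles $L_1,\dots,L_m$ defined by the coordinates $y_1,\dots,y_m$. We put
$$ b_i=b_i(V)\in H^{2i-1}(\Pi),\qquad e_j=\text{the first Chern class of }L_j\in H^2(\Pi), $$
and we abbreviate the exterior algebra on the symbols $b_i$, for $i$ odd and $3\le i\le n$, by $\Ext(b)$.

We use the theorem of Borel and Yang \cite{BY} for the group $\SL_n$ over $\Q$: \emph{the algebra of invariant forms on $\SL_n(\R)/\SO_n$ maps isomorphically onto the cohomology of the discrete group $\SL_n(\Q)$.} In particular, $\Ext(b)$ injects into $H^\bullet(\SL_n(\Q))$.

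\begin{lemma}\label{lem:Pi}
The classes $b_i$ and $e_j$ generate a subalgebra of $H^\bullet(\Pi)$ isomorphic to
$$ \Ext(b)\otimes\R[e_1,\dots,e_m]/(e_1,\dots,e_m)^{n+1}. $$
\end{lemma}

\begin{proof}
For every principal $\Pi$-bundle $P$ over a manifold, the $L_j$ are foliated bundles on $P\times_\Pi\R^n$, where the codimension is $n$. By Bott's vanishing theorem, the monomials $e^\alpha$ with $|\alpha|>n$ vanish there. They thus vanish on every finite subcomplex of $B\Pi$, and hence in $H^\bullet(\Pi)$. It remains to show that the products $b_Ie^\alpha$ with $|\alpha|\le n$ are independent, where $I$ may now be empty.

The transformations with $g=1$, $k=0$, and constant $\ell_j$ form a central subgroup $(\Q/\Z)^m$. The quotient by it is
$$ \overline\Pi=\SL_n(\Q)\ltimes A,\qquad A=\Q^n\oplus\big((\Q^n)^*\big)^m. $$
An abelian torsion group has no real cohomology in positive degrees, so $H^\bullet(\Pi)=H^\bullet(\overline\Pi)$.

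We first restrict $e_j$ to $A$. The transformations with $g=1$, with $k\in\Z^n$, and with linear $\ell_j$ having integer coefficients form an abelian subgroup $A_\Z\subset\Pi$. It maps isomorphically onto a lattice in $A$, and $H^\bullet(A)=H^\bullet(A_\Z)=\Ext\mathrm{Hom}(A,\R)$. Let $(x,a_1,\dots,a_m)$ be the coordinates on the torus $(A\otimes\R)/A_\Z$. On this torus $L_j$ is the Poincar\'e bundle, whose sections are the functions $f$ with
$$ f(x+k,a_1+\ell_1,\dots,a_m+\ell_m)=e^{2\pi\ii\,\ell_j(x)}f(x,a_1,\dots,a_m). $$
It has the connection $\dd-2\pi\ii\sum_\nu a_{j\nu}\,\dd x_\nu$, whose Chern form is
$$ \omega_j=\sum_{\nu=1}^n\dd a_{j\nu}\wedge\dd x_\nu . $$
The monomials $\omega^\alpha$ with $|\alpha|\le n$ are non-zero. They have distinct multidegrees in $a_1,\dots,a_m$, so they are independent. They are also invariant under $\SL_n(\Q)$.

Consider now the Hochschild--Serre spectral sequence
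$$ E_2^{s,t}=H^s\big(\SL_n(\Q);\Ext^t\mathrm{Hom}(A,\R)\big)\ \Longrightarrow\ H^{s+t}(\overline\Pi). $$
The automorphism of $\overline\Pi$ which is the identity on $\SL_n(\Q)$ and the multiplication by $2$ on $A$ acts on the row $t$ by $2^t$. Hence all differentials vanish. The class $b_Ie^\alpha$ is represented in $E_2=E_\infty$ by $b_I\otimes\omega^\alpha$. The coefficient modules are algebraic representations of $\SL_n$, so their invariants are direct summands. By the theorem of Borel and Yang, the elements $b_I\otimes\omega^\alpha$ are therefore independent.
\end{proof}

\subsubsection{The foliations}

Let $\lambda=(\lambda_0,\dots,\lambda_m)$ be a tuple of positive integers. Let the circle act on $\C^{m+1}$ with these weights. This action commutes with \eqref{eq:action}. Its orbits form a singular foliation on $\R^n\times\C^{m+1}$ with singular set $\R^n\times\{0\}$, and we restrict it to the unit spheres around this set. Thus $G=\Pi\times S^1$ acts locally freely on
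$$ Y=\R^n\times S^{2m+1}, $$
and Example \ref{ex:quotient} provides foliations of codimension $n+2m$.

Let $\mathfrak p_\lambda\subset\R[u_0,\dots,u_m]$ be the ideal of the line through the point $\lambda$, and put
$$ R_\lambda=\R[u_0,\dots,u_m]\big/\big((u_0u_1\cdots u_m)+\mathfrak p_\lambda^{\,n+1}\big), $$
where the $u_j$ have cohomological degree two. We denote the elementary symmetric polynomials by $\sigma_j$.

\begin{proposition}\label{prop:model}
There is a real analytic foliation of codimension $n+2m$ on a manifold $M$ with the following properties.
\begin{enumerate}
\item There is an exact sequence $0\to K\to N\to V\to0$ of foliated bundles, in which $V$ is flat with holonomy in $\SL_n(\Q)$ and $K$ is metric of rank $2m$.
\item There is an injective algebra morphism $\Ext(b)\otimes R_\lambda\to H^\bullet(M)$ which sends $b_i$ to $b_i(V)$ and $\sigma_j(u_0^2,\dots,u_m^2)$ to $p_j(K)$.
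\end{enumerate}
\end{proposition}

\begin{proof}
We take $M=P\times_GY$ for a bundle $P$ to be chosen. The group $G$ preserves the projection $Y\to\R^n$. It acts on the base by affine maps and on the fibers by isometries. The equivariant sequence
$$ 0\to TS^{2m+1}/\mathfrak g\to TY/\mathfrak g\to T\R^n\to0 $$
therefore gives the first item, for every $P$.

Consider next the universal case $\mathbb M=EG\times_GY$. It is the sphere bundle of a sum of $m+1$ complex line bundles over $EG\times_G\R^n\simeq B\Pi\times\CP^\infty$. The cohomology of the base is $H^\bullet(\Pi)[t]$, and the Chern classes of these line bundles are
$$ u_0=\lambda_0t,\qquad u_j=\lambda_jt+e_j\quad(1\le j\le m). $$
The Euler class $\chi=u_0\cdots u_m$ is a polynomial in $t$ whose leading coefficient is a non-zero real number. By the Gysin sequence, $H^\bullet(\mathbb M)=H^\bullet(\Pi)[t]/(\chi)$, and this is a free $H^\bullet(\Pi)$-module with basis $1,t,\dots,t^m$. By Lemma \ref{lem:Pi} it contains the finite-dimensional subalgebra
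$$ \Ext(b)\otimes\R[t,e_1,\dots,e_m]\big/\big((\chi)+(e_1,\dots,e_m)^{n+1}\big). $$
Since the linear forms $e_j=u_j-(\lambda_j/\lambda_0)u_0$ generate $\mathfrak p_\lambda$, this subalgebra is $\Ext(b)\otimes R_\lambda$. Adding to $K$ the radial direction and the direction of the circle action, one obtains the sum of the line bundles. Hence the total Pontryagin class of $K$ is $\prod_j(1+u_j^2)$.

Finitely many singular cycles of $\mathbb M$ suffice to separate the elements of this subalgebra. They lie over $C\times\CP^\nu$ for some finite subcomplex $C\subset B\Pi$ and some $\nu$. Let $B_0$ be an open subset of a Euclidean space with the homotopy type of $C$. We let $P\to B_0\times\CP^\nu$ be the product of the induced $\Pi$-covering of $B_0$ with the Hopf fibration. Then $M=P\times_GY$ and its foliation are real analytic, and the second item holds.
\end{proof}

\subsection{Proof of Theorem \ref{thm:A} about independence}\label{sec:proofA}

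We need to know which Pontryagin classes survive in $R_\lambda$.

\begin{lemma}\label{lem:alg}
Let $\varphi$ be a non-zero polynomial in $p_1,\dots,p_m$, homogeneous of weight $w\le n+m$. Let $f$ be obtained from it by substituting $\sigma_j(u_0^2,\dots,u_m^2)$ for $p_j$. Then $f$ is non-zero in $R_\lambda$ for some $\lambda$.
\end{lemma}

\begin{proof}
The polynomial $f$ is homogeneous of degree $w$. It does not vanish identically on $\{u_0=0\}$, because the $\sigma_j(u_1^2,\dots,u_m^2)$ with $1\le j\le m$ are algebraically independent. So the rational function
$$ F=\frac{f}{u_0u_1\cdots u_m} $$
has a pole along $\{u_0=0\}$, and $\partial^nF/\partial u_0^n$ is not identically zero. Choose positive integers $\lambda_0,\dots,\lambda_m$ such that this derivative does not vanish at $\lambda$.

Suppose that $f=u_0\cdots u_m\,g+g'$ with $g'\in\mathfrak p_\lambda^{\,n+1}$. We may assume that $g$ is homogeneous of degree $w-m-1<n$, or zero. Then $F=g+g'/(u_0\cdots u_m)$. The $n$-th derivatives of the first summand are zero, and the second summand vanishes to order $n+1$ at $\lambda$. This contradicts the choice of $\lambda$.
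\end{proof}

\begin{proof}[Proof (of Theorem \ref{thm:A})]
Put $n=q-2m$. The monomials under consideration satisfy $|J|\le n+m<q$. Admissibility then excludes $1\in I$, so $I$ consists of odd integers between $3$ and $n$.

We may assume that $\xi$ is homogeneous. Write $\xi=\sum_Ih_I\varphi_I$, where $\varphi_I$ is a polynomial in $p_1,\dots,p_m$, homogeneous of weight at most $n+m$. Among the sets $I$ with $\varphi_I\ne0$, choose one, $I_0$, for which the degree of $h_I$ is maximal. Choose $\lambda$ by applying Lemma \ref{lem:alg} to $\varphi_{I_0}$, and let $\cF$ be the foliation of Proposition \ref{prop:model}.

By Equation \eqref{eq:formula} and because $b_1(V)=0$, the class $\xi(\cF)$ lies in the subalgebra $\Ext(b)\otimes R_\lambda$. The same equation shows that $h_I\varphi_I$ contributes $b_I\otimes\varphi_I(K)$, plus terms whose factor in $\Ext(b)$ has a degree smaller than that of $h_I$. The coefficient of $b_{I_0}$ in $\xi(\cF)$ is therefore $\varphi_{I_0}(K)$, which is non-zero by the choice of $\lambda$.
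\end{proof}

\begin{example}
For $n=3$, $m=1$, and $\lambda=(1,2)$, the relations in $R_\lambda$ are $u_0u_1=0$ and $(u_1-2u_0)^4=0$. They give $u_1^4=-16u_0^4$, and $u_0^4$ spans the part of degree eight. We obtain a foliation of codimension five with
$$ (h_3p_1^2)(\cF)=b_3\,(u_0^4+u_1^4)=-15\,b_3\,u_0^4\neq0 . $$
\end{example}

\subsection{Proof of Theorem \ref{thm:B} about non-vanishing}\label{sec:proofB}

We use Thurston's theorem \cite{Th74a} that the classifying space of smooth Haefliger structures of codimension $q$ with trivialized normal bundle is $(q+1)$-connected. For $q=2$ it implies that the tautological plane bundle on $\CP^2$ is the normal bundle of a Haefliger structure. Every Haefliger structure is induced from a foliation, so there is a smooth foliation of codimension two whose class $p_1$ is non-zero on some $4$-cycle.

\begin{proof}[Proof (of Theorem \ref{thm:B})]
As before, $|J|<q$ implies $1\notin I$. Put $n=\max I$ and $v=(n+1)/2$. Since $p_J$ has at least $v$ factors, $|J|=2v+2s$ for some $s\ge0$.

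Let $M_1$ be given by Proposition \ref{prop:model} for $m=1$, with $\lambda$ chosen by Lemma \ref{lem:alg} for $\varphi=p_1^v$. Its codimension is $n+2$. Let $\nabla^K$ be a metric Bott connection on the plane bundle $K$, and put $y=p_1(\nabla^K)$. There is a cycle $z_1$ in $M_1$ on which $b_I(V)\,y^v$ is non-zero. By Bott's vanishing theorem, $y^{v+1}=0$ as a form.

Let $M_2$ be the product of $s$ copies of the foliation of codimension two described above. We denote the Pontryagin classes of the copies by $\varepsilon_1,\dots,\varepsilon_s$ and the product of their $4$-cycles by $z_2$. The product foliation on $M_1\times M_2$ has codimension $n+2+2s=|J|+1\le q$. We make it equal to $q$ by multiplying $M_2$ with a Euclidean space foliated by points.

Let $N_2$ be the normal bundle on $M_2$. We apply Lemma \ref{lem:formula} to the subbundle $K\oplus N_2$, using $\nabla^K$ on the first summand both as the Bott connection and as the metric connection. The form \eqref{eq:general} is then the sum of a closed form representing $b_I(V)\,p_J(K\oplus N_2)$ and of terms $\beta\,y^{k}\eta$. Here $\eta$ is a form on $M_2$, and $\beta$ is a product of forms $b_i(V)$ whose degree is smaller than that of $b_I(V)$. For degree reasons such a term can contribute to the integral over $z_1\times z_2$ only if $k>v$, in which case it is zero.

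The integral over $z_1\times z_2$ is thus a non-zero multiple of the coefficient of $y^v\varepsilon_1\cdots\varepsilon_s$ in
$$ p_J(K\oplus N_2)=\prod_{k}\sigma_{j_k}(y,\varepsilon_1,\dots,\varepsilon_s). $$
This polynomial has non-negative coefficients. The monomial in question does occur: take $y$ from $v$ of the factors, and distribute $\varepsilon_1,\dots,\varepsilon_s$ over the $s$ places which remain.
\end{proof}

\begin{remark}\label{rem:closed}
If $\xi(\cF)\neq0$, then by Thom's theorem this class is non-zero on a closed oriented manifold $M'$ mapping to $M$. For large $k$, the normal bundle of the induced Haefliger structure on $M'\times(S^1)^k$ embeds into the tangent bundle. In codimension at least two, Thurston's existence theorem \cite{Th74b} then provides a smooth foliation of $M'\times(S^1)^k$ which is homotopic to this Haefliger structure. So $\xi$ is non-zero on a foliated closed manifold as well.
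\end{remark}

\subsection{Examples on closed manifolds: proof of Theorem \ref{thm:closed}}\label{sec:closed}

Let $r\ge5$ be odd and put $n=r^2$. Let $D$ be a central division algebra of degree $r$ over $\Q$. Since $r$ is odd, $D\otimes\R$ is the algebra of real $r\times r$ matrices. Choose an order $\mathcal O\subset D$ and a torsion-free subgroup $\Delta$ of finite index in the group of its elements of reduced norm one. Then $\Delta$ is discrete and cocompact in $\SL_r(\R)$ \cite{BHC}. With $X=\SL_r(\R)/\SO_r$, the quotient $\Sigma=\Delta\backslash X$ is a closed oriented manifold. Let $S=\R^r$ be the standard representation. We use the same letter for a representation of $\Delta$ and for the flat bundle it defines. The product $b_3(S)b_5(S)\cdots b_r(S)$ is a volume form on $\Sigma$.

The group $\Delta$ acts on $\mathcal O$ by left multiplication, and hence on the lattice $\mathcal O\oplus\mathcal O^*$ in
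$$ U=(\mathcal O\oplus\mathcal O^*)\otimes\R\cong S^{\oplus r}\oplus(S^*)^{\oplus r}. $$
Let $(x,a)$ be the coordinates on $U$, and let $B$ be the quotient of $X\times U$ by $\Delta\ltimes(\mathcal O\oplus\mathcal O^*)$. It is a bundle of $2n$-dimensional tori over $\Sigma$. We lift the action to $X\times U\times\C$ by letting $\Delta$ act trivially on the last factor and by setting
$$ (k,\ell)\cdot(x,a,y)=\big(x+k,\ a+\ell,\ e^{2\pi\ii\,\ell(x)}y\big)\qquad\text{for }(k,\ell)\in\mathcal O\oplus\mathcal O^*. $$
This defines a Hermitian line bundle $L$ on $B$. It has the unitary connection $\dd-2\pi\ii\sum_\nu a_\nu\,\dd x_\nu$, with Chern form $\omega=\sum_\nu\dd a_\nu\wedge\dd x_\nu$. We have
\begin{equation}\label{eq:volume}
\omega^{n+1}=0\qquad\text{and}\qquad\int_Bb_3(S)\,b_5(S)\cdots b_r(S)\ \omega^n\neq0 .
\end{equation}

For $0\le j\le r$, let $U_j\subset U$ be the sum of the first $j$ copies of $S$ and of the last $r-j$ copies of $S^*$. It is invariant under $\Delta$, and $\omega$ vanishes on it. The images of the sets $X\times(u+U_j)$ are the leaves of a foliation $\cG_j$ of codimension $n$ on $B$. Its normal bundle is the flat foliated bundle
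$$ V_j=U/U_j\cong S^{\oplus(r-j)}\oplus(S^*)^{\oplus j}. $$
Let $M$ be the bundle of unit spheres in $L\oplus\R$. It is a closed manifold, and $H^\bullet(B)$ injects into $H^\bullet(M)$ because $M\to B$ has a section. The connection on $L$ is flat along the leaves of $\cG_j$. The horizontal lift of $T\cG_j$ is therefore tangent to a real analytic foliation $\cF_j$ on $M$, of codimension $q=n+2$.

\begin{proof}[Proof (of Theorem \ref{thm:closed})]
We have $TB=T\Sigma\oplus U$ and $T\cG_j=T\Sigma\oplus U_j$. A metric identifies the vector bundles $S$ and $S^*$. Inside $S\oplus S^*$ we can then rotate one summand into the other. This gives a homotopy of plane fields from $T\cG_j$ to $T\cG_{j+1}$, and its horizontal lift proves the first item.

The normal bundle of $\cF_j$ is an extension of $V_j$ by the tangent bundle $K$ of the fibers of $M\to B$. Parallel transport acts on these fibers by rotations, so $K$ is a metric foliated subbundle. From $K\oplus\R\cong L\oplus\R$ we get $p_1(K)=[\omega]^2$. The monomial $h_5p_1^{(n-1)/2}$ is admissible and rigid, since $5+(n-1)=q+2$. Equation \eqref{eq:formula}, together with $\omega^{n+1}=0$, gives
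$$ \big(h_5\,p_1^{(n-1)/2}\big)(\cF_j)=b_5(V_j)\,[\omega]^{n-1}=(r-2j)\ b_5(S)\,[\omega]^{n-1}. $$
The class $b_5(S)[\omega]^{n-1}$ is non-zero by \eqref{eq:volume}. The numbers $r-2j$ are odd and pairwise distinct, which proves the second item.
\end{proof}

\begin{example}
For $r=5$, the manifold $M$ has dimension $66$ and carries six foliations of codimension $27$. The foliation $\cF_0$ is a flat bundle with fiber $\mathbb T^{25}\times S^2$. Its holonomy group $\Delta\ltimes\mathcal O^*$ acts by the volume preserving maps $(x,y)\mapsto(gx,\ \rho_{2\pi\ell(x)}\,y)$, where $\rho_\theta$ is the rotation of $S^2$ by the angle $\theta$ about a fixed axis.
\end{example}

\section{The characteristic classes of holomorphic foliations}\label{sec:hol}

In this section forms and cohomology have complex coefficients. The definitions of Section \ref{sec:formula} carry over to a holomorphic foliation of codimension $q$. The ideal $\cI$ is now generated by the holomorphic $1$-forms vanishing on the leaves, the transition matrices of foliated bundles are required to be holomorphic, and $c_i(\nabla)$ is the usual Chern form. Given a trivialization of the normal bundle, with trivial connection $\nabla^0$, the characteristic morphism on $W_q$ is defined by $c_i\mapsto c_i(\nabla)$ and $h_i\mapsto c_i(\nabla^0,\nabla)$. Two Bott connections $\nabla$ and $\nabla'$ on the same foliated bundle differ by a matrix with entries in $\cI$, and consequently
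\begin{equation}\label{eq:filtration}
c_i(\nabla,\nabla')\in\cI^i .
\end{equation}

\subsection{The regular part of a linear singular foliation}

We choose linear forms $D_1,\dots,D_{2q}$ in variables $t_1,\dots,t_q$, with integer coefficients, such that:
\begin{enumerate}
\item any $q$ of them are linearly independent,
\item the polynomials $\gamma_i=\sigma_i(D_1,\dots,D_{2q})$, for $1\le i\le q$, have no common zero in $\C^q$ except the origin.
\end{enumerate}
This is possible. Indeed, the equations $\sigma_1=\dots=\sigma_q=0$ define a cone of dimension $q$ in $\C^{2q}$, and a general linear subspace of dimension $q$ meets this cone only at the origin. Both conditions thus define non-empty Zariski open sets of coefficient matrices, and the integer matrices are Zariski dense.

Let $T=(\C^*)^q$ act on $\C^{2q}$ with the weights $D_1,\dots,D_{2q}$. Its orbits are the leaves of a singular foliation. By the first condition, the regular part of this foliation is
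$$ Z=\{z\in\C^{2q} : \text{at least $q$ coordinates of $z$ are non-zero}\}, $$
and the action on $Z$ is locally free. Put $R=\C[t_1,\dots,t_q]/(t_1,\dots,t_q)^{q+1}$, where the $t_i$ have cohomological degree two.

\begin{lemma}\label{lem:Z}
The natural map $H^\bullet(BT)=\C[t_1,\dots,t_q]\to H^\bullet_T(Z)$ induces an isomorphism $R\cong H_T^\bullet(Z)$.
\end{lemma}

\begin{proof}
The complement of $Z$ is a union of linear subspaces of complex codimension $q+1$. So $Z$ is $2q$-connected, and the map is an isomorphism in degrees up to $2q$. We show that $H^\bullet_T(Z)$ vanishes in higher degrees.

For $0\le k\le q$, let $Z_k$ be the open set of points for which at least $q$ of the first $q+k$ coordinates are non-zero, and let $Z_{-1}=\emptyset$. Then $Z_k\setminus Z_{k-1}$ is a disjoint union of closed invariant submanifolds of $Z_k$ of codimension $k$. Up to the order of the coordinates, each of them is $(\C^*)^q\times\{0\}^k\times\C^{q-k}$. The torus acts on the first factor transitively with a finite stabilizer, so the equivariant cohomology of such a submanifold is $\C$, in degree zero. By the Gysin sequence and by induction on $k$, $H^\bullet_T(Z_k)$ vanishes in degrees above $2k$. Finally, $Z_q=Z$.
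\end{proof}

Equip $\Ext(h_1,\dots,h_q)\otimes R$ with the differential $\dd h_i=\gamma_i$.

\begin{lemma}\label{lem:split}
The morphism $W_q\to\Ext(h_1,\dots,h_q)\otimes R$ which fixes the $h_i$ and sends $c_i$ to $\gamma_i$ is injective in cohomology.
\end{lemma}

\begin{proof}
By the second condition, the $\gamma_i$ form a homogeneous system of parameters of $\C[t_1,\dots,t_q]$. They are thus algebraically independent, and $\C[t_1,\dots,t_q]$ is a graded free module over $\C[\gamma_1,\dots,\gamma_q]$, with a homogeneous basis containing $1$. Taking the coefficient of $1$ defines a $\C[\gamma_1,\dots,\gamma_q]$-linear retraction which preserves degrees. It descends to a retraction $R\to\C[c_1,\dots,c_q]_q$. Tensoring with the exterior algebra, we obtain a chain map which is left inverse to the given morphism.
\end{proof}

\subsection{Proof of Theorem \ref{thm:hol} about injectivity}

Choose $\nu$ with $2\nu\geq q^2+2q$, which is the top degree of $W_q$. Apply Example \ref{ex:quotient} to the action of $T$ on $Z$ and to the principal bundle $P=(\C^{\nu+1}\setminus\{0\})^q$ over $(\CP^\nu)^q$. This gives an algebraic foliation of codimension $q$ on the quasi-projective manifold $X=P\times_TZ$. Let $M\to X$ be the bundle of frames of its normal bundle $N$. We equip $M$ with the inverse image of the foliation, whose normal bundle is trivialized tautologically.

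\begin{proof}[Proof (of Theorem \ref{thm:hol})]
The coordinate characters of $T$ define $q$ foliated line bundles on $X$. Choose a Bott connection on each of them. By Bott's vanishing theorem, sending $t_i$ to the corresponding Chern form defines a morphism of differential graded algebras
$$ \kappa\colon R\to\Omega^\bullet(X). $$
Since $P$ is $2\nu$-connected, Lemma \ref{lem:Z} shows that $\kappa$ induces an isomorphism in cohomology in degrees up to $2\nu$.

The equivariant bundle $TZ=Z\times\C^{2q}$ gives a foliated bundle $E$ on $X$, together with an exact sequence of foliated bundles
$$ 0\to X\times\C^q\to E\to N\to0 . $$
We have two Bott connections on $E$. The first one, $\nabla'$, is induced by the connections on the line bundles, and it satisfies $c_i(\nabla')=\kappa(\gamma_i)$. The second one, $\nabla''$, is constructed as in Lemma \ref{lem:formula}. It restricts to the trivial connection on $X\times\C^q$ and induces a Bott connection $\nabla$ on $N$, so that $c_i(\nabla'')=c_i(\nabla)$. By \eqref{eq:filtration}, the forms $\beta_i=c_i(\nabla'',\nabla')$ satisfy
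$$ \beta_i\in\cI^i\qquad\text{and}\qquad\dd\beta_i=\kappa(\gamma_i)-c_i(\nabla). $$

Let $\eta_i=c_i(\nabla^0,\nabla)$ be the forms on $M$ which represent the $h_i$. On $M\times[0,1]$, the differential of $\eta_i+s\beta_i$ is $c_i(\nabla)+\dd s\wedge\beta_i+s\,\dd\beta_i$, which lies in the ideal generated by $\cI^i$. Hence
$$ h_i\mapsto\eta_i+s\beta_i,\qquad c_i\mapsto\dd(\eta_i+s\beta_i) $$
defines a morphism $W_q\to\Omega^\bullet(M\times[0,1])$. At $s=0$ it is the characteristic morphism. We may therefore compute the induced map in cohomology at $s=1$, where the morphism factors as
$$ W_q\longrightarrow\Ext(h_1,\dots,h_q)\otimes R\xrightarrow{\ \mathrm{id}\otimes\kappa\ }\Ext(h_1,\dots,h_q)\otimes\Omega^\bullet(X)\longrightarrow\Omega^\bullet(M). $$
In the third algebra $\dd h_i=\kappa(\gamma_i)$, and the last arrow sends $h_i$ to $\eta_i+\beta_i$.

The first arrow is injective in cohomology by Lemma \ref{lem:split}. The mapping cone of $\kappa$ has no cohomology in degrees up to $2\nu$. The same then holds for the cone of $\mathrm{id}\otimes\kappa$, which is filtered by the number of factors $h_i$ with quotients that are sums of copies of the first cone, shifted to higher degrees. So the second arrow is injective in cohomology in degrees up to $2\nu$. Finally, the forms $\eta_i+\beta_i$ restrict on each fiber $\mathrm{GL}_q(\C)$ to the standard exterior generators of its cohomology. The last arrow is thus a quasi-isomorphism, by Chevalley's theorem on the cohomology of principal bundles \cite{GHV}. Since $W_q$ vanishes in degrees above $2\nu$, the composition is injective in cohomology.
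\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{Baker} D. Baker, \emph{On a class of foliations and the evaluation of their characteristic classes}, Comment. Math. Helv. \textbf{53} (1978), 334--363.

\bibitem{BB} P. Baum and R. Bott, \emph{Singularities of holomorphic foliations}, J. Differential Geom. \textbf{7} (1972), 279--342.

\bibitem{BR} I. N. Bernstein and B. I. Rosenfeld, \emph{Characteristic classes of foliations}, Funct. Anal. Appl. \textbf{6} (1972), 60--61.

\bibitem{Borel} A. Borel, \emph{Stable real cohomology of arithmetic groups}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{7} (1974), 235--272.

\bibitem{BHC} A. Borel and Harish-Chandra, \emph{Arithmetic subgroups of algebraic groups}, Ann. of Math. \textbf{75} (1962), 485--535.

\bibitem{BY} A. Borel and J. Yang, \emph{The rank conjecture for number fields}, Math. Res. Lett. \textbf{1} (1994), 689--699.

\bibitem{Bott} R. Bott, \emph{Lectures on characteristic classes and foliations}, in: Lecture Notes in Math. \textbf{279}, Springer, 1972, 1--94.

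\bibitem{BH} R. Bott and A. Haefliger, \emph{On characteristic classes of $\Gamma$-foliations}, Bull. Amer. Math. Soc. \textbf{78} (1972), 1039--1044.

\bibitem{CS} M. Corr\^ea and T. Suwa, \emph{On functoriality of Baum--Bott residues}, arXiv:2501.15133.

\bibitem{DJ} M. W. Davis and T. Januszkiewicz, \emph{Convex polytopes, Coxeter orbifolds and torus actions}, Duke Math. J. \textbf{62} (1991), 417--451.

\bibitem{Fuks} D. B. Fuks, \emph{Non-trivialit\'e des classes caract\'eristiques de $\mathfrak g$-structures. Applications aux classes caract\'eristiques de feuilletages}, C. R. Acad. Sci. Paris S\'er. A \textbf{284} (1977), 1017--1019.

\bibitem{GF} I. M. Gelfand and D. B. Fuks, \emph{Cohomology of the Lie algebra of formal vector fields}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{34} (1970), 322--337.

\bibitem{GHV} W. Greub, S. Halperin, and R. Vanstone, \emph{Connections, curvature, and cohomology}, Vol. III, Academic Press, 1976.

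\bibitem{He73} J. L. Heitsch, \emph{Deformations of secondary characteristic classes}, Topology \textbf{12} (1973), 381--388.

\bibitem{He78} J. L. Heitsch, \emph{Independent variation of secondary classes}, Ann. of Math. \textbf{108} (1978), 421--460.

\bibitem{Hu81} S. Hurder, \emph{On the secondary classes of foliations with trivial normal bundles}, Comment. Math. Helv. \textbf{56} (1981), 307--326.

\bibitem{Hu82} S. Hurder, \emph{Independent rigid secondary classes for holomorphic foliations}, Invent. Math. \textbf{66} (1982), 313--323.

\bibitem{Hu83} S. Hurder, \emph{Global invariants for measured foliations}, Trans. Amer. Math. Soc. \textbf{280} (1983), 367--391.

\bibitem{Hu09} S. Hurder, \emph{Classifying foliations}, in: Foliations, geometry, and topology, Contemp. Math. \textbf{498}, Amer. Math. Soc., 2009, 1--65.

\bibitem{Hu24} S. Hurder, \emph{Rigid secondary characteristic classes}, preprint, 2024.

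\bibitem{KT} F. W. Kamber and Ph. Tondeur, \emph{Foliated bundles and characteristic classes}, Lecture Notes in Math. \textbf{493}, Springer, 1975.

\bibitem{LLS} C. Laurent-Gengoux, S. Lavau, and T. Strobl, \emph{The universal Lie $\infty$-algebroid of a singular foliation}, Doc. Math. \textbf{25} (2020), 1571--1652; arXiv:1806.00475.

\bibitem{Lavau} S. Lavau, \emph{The modular class of a singular foliation}, J. Geom. Phys. \textbf{192} (2023), 104902.

\bibitem{Lawson} H. B. Lawson, \emph{The quantitative theory of foliations}, CBMS Regional Conference Series \textbf{27}, Amer. Math. Soc., 1977.

\bibitem{Th72} W. Thurston, \emph{Noncobordant foliations of $S^3$}, Bull. Amer. Math. Soc. \textbf{78} (1972), 511--514.

\bibitem{Th74a} W. Thurston, \emph{Foliations and groups of diffeomorphisms}, Bull. Amer. Math. Soc. \textbf{80} (1974), 304--307.

\bibitem{Th74b} W. Thurston, \emph{The theory of foliations of codimension greater than one}, Comment. Math. Helv. \textbf{49} (1974), 214--231.

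\end{thebibliography}

\end{document}
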